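\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\even}{\mathrm{ev}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Eu}{Euler}
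\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Log}{Log}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Integral Structures for Toric Bundles and Torus Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The total descendant potentials of a toric bundle $E\to B$ and of its fixed locus are related by a loop group operator. We show that the Borel sum of this operator is an isomorphism of integral $K$-groups, written in cohomology by means of the Gamma class. Neither semisimplicity nor convergence is assumed for $B$, and the result holds for every fiberwise torus action whose fixed locus is finite over $B$. For an arbitrary torus action, we show that the non-semisimple Gamma conjecture passes from the fixed locus to the ambient variety. In the proof we (i) identify the equivariant operator with a $K$-theoretic stable envelope, and (ii) follow it through finitely many mutations to the non-equivariant limit.
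\end{abstract}

\maketitle

\section{Introduction}

Coates, Givental and Tseng \cite{CGT} proved that a loop group operator transforms the all-genus Gromov--Witten potential of the fixed locus of a toric bundle into that of the total space. Our aim is to determine this operator. The answer involves $K$-theory and the Gamma class, so we first review how these enter genus-zero Gromov--Witten theory. For the quantization formalism we refer to \cite{CG,Giv}, and for the Gamma class to \cite{IrICM}.

\subsection{Genus-Zero Theory Over a Base}

Fix a smooth projective variety $B$ with an ample line bundle. Let $X$ be a smooth projective variety, possibly disconnected, with a morphism $\pi\colon X\to B$ and an integral ample class $\omega$. We count curves of class $d$ with the weight $x^{\omega\cdot d}Q^{\deg\pi_*d}$. The variable $Q$ always remains formal. An analytic statement about a series in $Q$ is a statement about each coefficient, on a domain of parameters which is the same for all coefficients.

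Write $\star$ for the quantum product on $H^*(X)$ at $\tau\in H^{\even}(X)$. The fundamental solution $L_X(\tau,z)$ is defined by
\[
(a,L_Xb)=(a,b)+\sum_{d,n}\frac{x^{\omega\cdot d}Q^{\deg\pi_*d}}{n!}
\Big\langle a,\tau,\dots,\tau,\frac{b}{-z-\psi}\Big\rangle_{0,n+2,d}.
\]
It is the operator $S_X(\tau,-z)$ of \cite{CGT}, and it satisfies $L_X(-z)^*L_X(z)=1$.

We call $X$ \emph{convergent over $B$} if for every bounded $D\subset H^{\even}(X)$ there is $\epsilon>0$ such that $\star$ converges on $\{|x|<\epsilon\}\times D$. When $B$ is a point this is, by the divisor and dimension axioms, the usual convergence near the large radius limit. The divisor equation
\begin{equation}\label{eq:divisor}
L_X(\tau+t\omega,z)\big|_{x=1}=L_X(\tau,z)\big|_{x=e^t}\,e^{-t\omega/z}
\end{equation}
then allows us to put $x=1$. We work on the connected open set $U\subset H^{\even}(X)$ which is the union of the sets $D+\{t\omega:|e^t|<\epsilon\}$ over balls $D$ about the origin.

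\subsection{The Gamma Framing}

Let $K(X)$ be the topological $K$-group $K^0\oplus K^1$ modulo torsion. Put $\Ch=(2\pi\ii/z)^{\deg/2}\ch$, and let $\delta_j$ be the Chern roots of $TX$. Following Iritani \cite{IrInt} and Katzarkov--Kontsevich--Pantev \cite{KKP}, define
\begin{equation}\label{eq:Psi}
\Psi_X(V)=\Ch(V)\prod_j\sqrt{\tfrac{z}{2\pi}}\;z^{\delta_j/z}\,\Gamma\Big(1+\frac{\delta_j}{z}\Big),
\qquad Y_X=L_X\Psi_X .
\end{equation}
Let $\sE$ be the Euler vector field and let $\mu=\frac12(\deg-\dim X)$. Then
\begin{gather}
z\partial_vY_X=-v\star Y_X,\qquad z^2\partial_zY_X=(\sE\star{}-z\mu)Y_X,\label{eq:QDE}\\
\big(Y_X(e^{-\pi\ii}z)V,\;Y_X(z)W\big)=\chi(V,W).\label{eq:pairing}
\end{gather}
Here $\chi$ is the Euler form, multiplied by $-\ii$ on $K^1$; see \cite[\S1.3]{IrICM}. All our maps preserve parity, so this constant will play no role.

\subsection{The Gamma Conjecture}\label{sec:Gamma}

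A \emph{wide sector} in direction $\phi$ is a set $\{|\arg z-\phi|<\frac\pi2+\varepsilon,\ 0<|z|<\varepsilon\}$. A function is \emph{moderate} if it is $O(|z|^{-n})$ for some $n$, and \emph{exponentially small} if it is $O(e^{-c/|z|})$ for some $c>0$. All estimates and asymptotic expansions are understood to be locally uniform in the parameters. Call $\tau\in U$ \emph{generic} if the number of distinct eigenvalues $u_i$ of $\sE\star$ modulo $Q$ is maximal there.

\begin{conjecture}[Gamma Conjecture over $B$]\label{conj}
The variety $X$ is convergent over $B$. If $\tau$ is generic and the numbers $\Im(e^{-\ii\phi}u_i)$ are distinct, then there is a decomposition $K(X)=\bigoplus_iK_i$ over $\ZZ$ such that $e^{u_i/z}Y_XV$ is moderate on a wide sector in direction $\phi$ for all $V\in K_i$.
\end{conjecture}

When $B$ is a point, this says that the quantum connection has exponential type and that its Stokes structure is defined over the Gamma lattice. It is the topological form of the conjectures of \cite{KKP} and of Sanda--Shamoto \cite{SS}; see \cite[\S2.4]{IrICM}. In the semisimple case it is a $K$-theoretic version of Dubrovin's conjecture \cite{Dub} and of Gamma Conjecture~II \cite{GGI}. Known cases include Grassmannians \cite{GGI}, toric Fano manifolds \cite{FZ}, del Pezzo surfaces \cite{HKLS}, and Fano complete intersections of index greater than one \cite{SS}.

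At the other extreme, \emph{Conjecture~\ref{conj} is automatic if $X\to B$ is finite}. Only finitely many curve classes then contribute to each power of $Q$. Let $\tau^0$ be the component of $\tau$ in $H^0(X)$. By the string, divisor and dimension axioms, each $Q$-coefficient of $L_Xe^{\tau^0/z}$ is polynomial in $x$ and $z^{-1}$ and entire in $\tau$. The $K_i$ are the $K$-groups of the connected components.

\subsection{Loop Group Operators}

Let $\cD$ and $\cA$ denote total descendant and ancestor potentials. The operators in \cite{CGT} are ordered products $M=S_E(\tau)^{-1}R(-z)S_F(\sigma)$, where $R$ is a power series in $z$ with $R(-z)^*R(z)=1$. The relation $\cD_E=\widehat M\cD_F$ stands for
\begin{equation}\label{eq:ancestor}
\cA_E(\tau)=\widehat{R(-z)}\,\cA_F(\sigma),
\end{equation}
where we omit factors independent of the ancestor variables.

The series $R$ usually diverges, so the three factors of $M$ cannot be multiplied as they stand. We say that $R$ has \emph{Borel sum} $\cR$ if $\cR$ is holomorphic on a wide sector in direction $0$ and has $R$ as its Gevrey-$1$ asymptotic expansion. By Watson's lemma $\cR$ is unique. We say that $M$ is \emph{induced by} a homomorphism $\kappa\colon K(F)\to K(E)$ if $R$ has a Borel sum $\cR$ and
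\begin{equation}\label{eq:induced}
L_E(\tau,z)^{-1}\,\cR(z)\,L_F(\sigma,z)=\Psi_E\circ\kappa\circ\Psi_F^{-1}.
\end{equation}
The left-hand side is the sum of $M(-z)$. The right-hand side contains no Gromov--Witten invariants.

For crepant toric wall-crossings the analogous operator is induced by a Fourier--Mukai transform \cite{CIJ}. For bundles, the genus-zero part of \cite{CGT} was made analytic by Koto \cite{Koto}, assuming convergence for the base. Its version for non-split projective bundles is due to Iritani--Koto, who predict a relation with the Gamma lattice \cite[Remark~1.11]{IK}. Relations of this kind were proved by Iritani for toric blow-ups \cite{IrGlobal}, and by Shen--Shoemaker for projective bundles and standard flips when only the contracted curves are counted \cite{ShSh}. The application to Virasoro constraints in \cite{CGT} has been extended to non-split projective bundles \cite{OAI}, and a proof for all smooth projective varieties has been announced \cite{LW}. We use none of these results.

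\subsection{Toric Bundles}

Let a complex torus $T$ act on a connected smooth projective variety $E$, and let $\pi\colon E\to B$ be a $T$-invariant morphism. Write $F=E^T$ for the fixed locus and $F_\alpha$ for its components. Our main result is:

\begin{theorem}\label{thm:main}
Suppose that $F\to B$ is finite. Then the ancestor correlators of $E$, in all genera, converge on a common domain $U$. For $\tau$ in a non-empty open subset of $U$ there is a grading-respecting loop group operator $M$ with $\cD_E=\widehat M\cD_F$ which is induced by a $K(B)$-linear isomorphism of lattices
\[
\kappa\colon K(F)\xrightarrow{\ \sim\ }K(E).
\]
The map $\kappa$ is an isometry on each $K(F_\alpha)$, and the components can be ordered so that $\chi\big(\kappa K(F_\alpha),\kappa K(F_\beta)\big)=0$ for $\alpha>\beta$.
\end{theorem}

A toric bundle, in the sense of \cite{CGT}, is a fiberwise toric quotient of a sum of line bundles on $B$. Its fixed locus consists of finitely many sections, say $n$. Applying $\kappa$ to the unit classes of these sections, we obtain:

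\begin{corollary}
Let $E\to B$ be a toric bundle over any smooth projective base. There is a basis $\cE_1,\dots,\cE_n\in K^0(E)$ of $K(E)$ over $K(B)$, with $\pi_*(\cE_\alpha^\vee\otimes\cE_\beta)=\delta_{\alpha\beta}$ for $\alpha\ge\beta$, such that $\cD_E=\widehat M\cD_B^{\otimes n}$ and the sum of $M(-z)$ is
\[
(a_1,\dots,a_n)\longmapsto\Big(\sum_\alpha\pi^*a_\alpha\cdot\Ch(\cE_\alpha)\Big)
\prod_j\sqrt{\tfrac{z}{2\pi}}\;z^{\delta_j/z}\,\Gamma\Big(1+\frac{\delta_j}{z}\Big).
\]
Here the $\delta_j$ are the Chern roots of the relative tangent bundle.
\end{corollary}

The same holds if the toric fiber is replaced by any smooth projective $T$-variety with finitely many fixed points. Theorem~\ref{thm:main} also allows $\pi$ to have singular fibers.

\subsection{General Torus Actions}

Theorem~\ref{thm:main} is false without the finiteness hypothesis. Let $\CC^\times$ act on $\PP^2$ with fixed locus $\PP^1\sqcup\{\mathrm{point}\}$. The form $\chi(V,W)-\chi(W,V)$ is divisible by $3$ on $\PP^2$ and takes the value $2$ on $\PP^1$, so $K(\PP^1)$ has no isometric embedding in $K(\PP^2)$. In general the groups $K(F_\alpha)$ must first be cut into the pieces given by Conjecture~\ref{conj}.

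\begin{theorem}\label{thm:general}
For an arbitrary torus action, if $F$ satisfies the Gamma Conjecture over $B$ then so does $E$. The lattices $(K_i,\chi)$ for $E$ are isometric to those for $F$.
\end{theorem}

\begin{corollary}
The Gamma Conjecture over a point holds for $E$ in each of the following cases:
\begin{enumerate}
\item $E$ is a toric bundle over a variety for which it holds;
\item $E$ has a torus action whose fixed locus contains no rational curves;
\item $E$ has a torus action whose fixed components are points, curves, abelian varieties or $K3$ surfaces.
\end{enumerate}
\end{corollary}

Indeed, the fixed components in (2) and (3) have classical genus-zero theory, except for $\PP^1$, which is itself covered by (2). We do not prove the converse of Theorem~\ref{thm:general}, nor that our decompositions of $K(E)$ lift to the derived category.

\section{The Proof of Theorems~\ref{thm:main} and~\ref{thm:general}}

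We first compute the equivariant version of $M$ near the large radius limit, for an arbitrary torus action. We then continue the answer analytically until the equivariant parameter vanishes.

\subsection{The Equivariant Theory}

Replacing $T$ by a generic one-parameter subgroup, we assume that $T=\CC^\times$. Write $H_T^*(\mathrm{pt})=\CC[\lambda]$ and $K_T(\mathrm{pt})=\ZZ[q^{\pm1}]$, and put $s=\lambda/z$. Homogeneous lifts of a basis identify $H_T^*(E)$ with $H^*(E)[\lambda]$. We treat $\lambda$ as a complex number. When $\lambda\neq0$, restriction identifies this space with $H^*(F)$.

From now on $L_E$, $\Psi_E$, $Y_E$ and $\cA_E$ are equivariant, and those of $F$ are not. In \eqref{eq:Psi} the class $q$ becomes $e^{2\pi\ii s}$. Equations \eqref{eq:QDE} and \eqref{eq:pairing} hold with the equivariant Euler form, and with $z\partial_z$ replaced by
\[
\vartheta=z\partial_z+\lambda\partial_\lambda .
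\]

Let $N$ be the normal bundle of $F$. Denote its $K$-theoretic roots by $N_j$, its weights by $w_j$, and its equivariant Chern roots by $\delta_j$. Let $w$ be a positive common multiple of all the weights. Let $h_\alpha$ be the weight of $\omega$ on $F_\alpha$, and let $h$ act on $H^*(F_\alpha)$ as $h_\alpha$. We replace $\omega$ by a multiple, so that $h_\alpha\in w\ZZ$.

\subsection{Stable Envelopes}\label{sec:stab}

The class $e_\alpha=\prod_{w_j<0}(1-N_j^{-1})$ on $F_\alpha$ is a polynomial in $q$ with constant term $1$ and invertible leading coefficient. It is therefore not a zero divisor, and the Morse filtration by the moment map gives short exact sequences in equivariant $K$-theory (the Atiyah--Bott lemma \cite{HaL}). Thus restriction to $F$ is injective. Moreover, for $v\in K(F_\alpha)$ there is a class in $K_T(E)$ which restricts to $e_\alpha v$ on $F_\alpha$, and to zero on the other $F_\beta$ with $h_\beta\ge h_\alpha$.

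Choose real numbers $\theta_\alpha$ which are distinct modulo $\ZZ$. Dividing with remainder by $e_\beta$, in order of decreasing $h_\beta$, we find a unique such class $\Stab(v)$ whose restriction to each $F_\beta\neq F_\alpha$ contains only powers $q^k$ with
\begin{equation}\label{eq:window}
0<k-(\theta_\beta-\theta_\alpha)<\deg_qe_\beta .
\end{equation}
This is the window condition which defines $K$-theoretic stable envelopes \cite{HL,Ok}. The map $\Stab\colon K(F)[q^{\pm1}]\to K_T(E)$ is $K(B)$-linear by uniqueness. It induces the Thom isomorphisms on the graded pieces of the Morse filtration. Hence it is an isomorphism, and $K_T(E)/(q-1)=K(E)$.

The inverse action of $T$ gives the \emph{opposite} envelopes. By localization, the Euler pairing between the two kinds is block triangular with invertible diagonal. So $\chi$ is perfect over $\CC[q^{\pm1}]$.

\begin{theorem}\label{thm:equivariant}
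For every torus action there are formal series $R$ and $\sigma$ such that \eqref{eq:ancestor} holds in the equivariant theory. If $F$ is convergent over $B$, then $\sigma$ and the coefficients of $R$ converge. Given $\theta$ and $\lambda_1>0$, there is $\tau'$ such that, for all $t\ll0$, the series $R$ has the Borel sum
\[
\cR=Y_E(\tau)\circ\Stab\circ\,Y_F(\sigma)^{-1}
\]
for $(\tau,\lambda)$ near $(\tau'+t\omega,\lambda_1)$. That is, the equivariant operator $M$ is induced by $\Stab$.
\end{theorem}

This is proved in \S\ref{sec:localization}.

\subsection{How Does the Lattice Reach the Limit?}

The exponents of the equivariant theory come in progressions $u_i+2\pi\ii\lambda\ZZ$. As the parameters move, the Borel sum jumps whenever two exponents have the same imaginary part. By \eqref{eq:pairing} the jumps are mutations with respect to the Euler form, so they preserve integrality (\S\ref{sec:walls}).

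The difficulty is that the walls accumulate as $\lambda\to0$. In \S\ref{sec:limit} we use the invariance of $q$ under $\lambda\mapsto\lambda+z$ to construct a path to $\lambda=0$ along which the $u_i$ are constant. We then show that the jumps near the end of this path are trivial. Equivariant Stokes data were previously computed for projective spaces \cite{CV,TV}, and by exact WKB analysis for $\PP^1$ \cite{FIMS}.

\section{Fixed-Point Localization}\label{sec:localization}

\subsection{Virtual Localization}

Let $L^{\tw}$ and $\cA^{\tw}$ refer to the theory of $F$ twisted by the inverse equivariant Euler class of $N$. Put $\Lambda=\frac1w\ZZ\setminus\{0\}$.

\begin{proposition}\label{pro:localization}
There are formal series $\rho=\tau|_F+O(x)$ and $R_1=1+O(x)$ such that
\[
L_E(\tau)=R_1L^{\tw}(\rho),\qquad \cA_E(\tau)=\widehat{R_1(-z)}\,\cA^{\tw}(\rho).
\]
Each coefficient of $R_1-1$ is a rational function of $z$ which vanishes at $z=\infty$ and has poles only where $s\in\Lambda$.
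\end{proposition}

\begin{proof}
For toric bundles this is proved in \cite[\S\S3.4--3.5]{CGT}. The remark at the end of that proof observes that the argument is general, apart from the treatment of moduli of one-dimensional orbits. We explain why these moduli need not be described.

A finite cover of $T$ acts on the domain of a fixed stable map. It acts trivially on the components which map to $F$. Any other component, called a leg, is rational and has at most two special points. Its tangent weights there have the form $w_j\lambda/k$ with $k$ a positive integer. A node joining a leg to a component in $F$ thus has non-zero smoothing weight, and it persists in all fixed deformations.

Cut the curve at any set of such nodes. Up to the usual finite symmetry groups, this identifies an open and closed part of the fixed locus with a fiber product, over $F$, of open and closed parts of the fixed loci for the pieces. The fixed part of the normalization sequence shows that the virtual class is the pullback of the product of virtual classes along the diagonal of $F$. The moving part shows that the localization integrands multiply, with an extra factor $\Eu(N)/(-\psi'-\psi)$ for each node. Here $\psi'$ is the cotangent class on the leg.

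Stabilization of the domain contracts all legs. Remove the maximal connected subcurves in $F$ which it does not contract. What remains consists of genus-zero trees: the ends, tails and stable edges of \cite{CGT}. Define their contributions as the localization integrals over those parts of the genus-zero fixed loci where the attaching points lie on legs. The same integrals occur in $L_E$, and in the one- and two-point descendant functions, when we cut around the markings which carry descendants.

The class $-\psi'$ is $w_j\lambda/k$ plus a nilpotent. So at each attaching point, each coefficient of a contribution is a finite combination of $1/(c-\psi)$ and its derivatives in $c$, taken at points $c=w_j\lambda/k$. The computation in \cite[\S\S3.4--3.5]{CGT} uses only these properties, and its identities hold with $c$ an indeterminate. It gives both formulas, and expresses $R_1-1$ as a sum of terms with poles at $z=w_j\lambda/k$.
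\end{proof}

Next we remove the twist. Let $\gamma(y)=\Gamma(1+y)/(\sqrt{2\pi y}\,y^ye^{-y})$ for $|\arg y|<\pi$. Take $\lambda$ near the positive real axis, and set $\log\delta_j=\log(-\delta_j)-\pi\ii$ when $w_j<0$. Using the roots of $N$, put
\[
a=\sum_j(\delta_j\log\delta_j-\delta_j),\qquad
\Gamma_+=\frac{\prod_{w_j>0}\gamma(\delta_j/z)}{\prod_{w_j<0}\gamma(-\delta_j/z)},\qquad
G=\Eu(N)^{1/2}e^{a/z}\,\Gamma_+ .
\]
The reflection formula for the Gamma function gives
\begin{equation}\label{eq:restriction}
\Psi_E(V)\big|_{F_\alpha}=G\,\Psi_F\big(V|_{F_\alpha}/e_\alpha\big),\qquad q=e^{2\pi\ii s}.
\end{equation}

The Stirling series of $G$ is the operator in the Quantum Riemann--Roch theorem \cite{CG}. As in \cite[\S4]{CGT}, that theorem provides a formal change of variables $\sigma=\rho-a+O(x)$ with the following property. The expansion at $z=0$ of
\[
R_2=L^{\tw}(\rho)\,G\,L_F(\sigma)^{-1}
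\]
is an invertible power series, and $\cA^{\tw}(\rho)=\widehat{R_2(-z)}\cA_F(\sigma)$. Thus \eqref{eq:ancestor} holds, where $R$ is the expansion of $R_1R_2$.

\subsection{Cancellation of Poles}

Both $L_E$ and $\Psi_E$ have poles at points of $\Lambda$. We show that these cancel on $K_T(E)$. For integer $s$ the argument is the usual construction of shift operators \cite{BMO,IrShift}; compare also the pole cancellation in \cite{AO}.

\begin{lemma}\label{lem:poles}
Let $V\in K_T(E)$, $s_0\in\Lambda$ and $t\in\CC$. Every coefficient of the formal series
\[
L_E\;x^{-s_0h}\,e^{-t(\omega/z-s_0h)}\,\Psi_E(V)
\]
is regular along $s=s_0$.
\end{lemma}

\begin{proof}
Let $m$ be the denominator of $s_0$, let $\zeta=e^{2\pi\ii s_0}\in T$, and put $\lambda'=\lambda-s_0z$. Let $\mathcal P$ be $\PP^1$ with an orbifold point of order $m$ at $\infty$. Let $\mathcal X\to\mathcal P$ be the bundle with fiber $E$ associated to the line bundle of degree $-s_0$.

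A two-dimensional torus acts on $\mathcal X$, with weight $-z$ on $T_0\mathcal P$ and with parameter $\lambda$ on the fiber over $0$. It acts with parameter $\lambda'$ on the fiber $[E/\langle\zeta\rangle]$ over $\infty$. Let $T'$ be the subtorus $\lambda'=0$.

Consider genus-zero twisted stable maps \cite{AGV} to $\mathcal X$ of degree one over $\mathcal P$, with one distinguished marking of order $m$ and some ordinary markings. Inside the $T'$-fixed locus, let $\mathcal Z$ consist of the maps whose horizontal component carries the distinguished marking over $\infty$. A node joining that component to a vertical one over $\infty$ has non-zero $T'$-weight. Hence $\mathcal Z$ is open and closed in the $T'$-fixed locus, and it is proper in each degree. The distinguished marking evaluates to $E^\zeta$.

Take $b\in H^*_T(E^\zeta)$, with equivariant parameter $\lambda'$. Insert $b$ at the distinguished marking, and insert classes $a_0,\tau,\dots,\tau$ from the fiber over $0$ at the other markings. Integrate over $[\mathcal Z]^{\mathrm{vir}}$ against the inverse Euler class of the virtual normal bundle. That bundle has non-zero $T'$-weights, so the integral is regular along $\lambda'=0$.

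We evaluate the integral by localization for the whole torus \cite{CKL,GP}. A fixed map is the constant section through a point of some $F_\alpha$, with a $T$-fixed map to $E$ attached over $0$. The section has $\omega$-degree $-s_0h_\alpha$. Its normal bundle has roots of degrees $-w_js_0=n_j+f_j$, where $n_j\in\ZZ$ and $0\le f_j<1$. The node contributes $1/(-z-\psi)$. The cohomology of the normal bundle, together with the gluing condition, contributes
\[
c_\alpha=\prod_j\frac{\prod_{k\le0}(\delta_j+kz)}{\prod_{k\le n_j}(\delta_j+kz)}
=\prod_jz^{-n_j}\frac{\Gamma(1+\delta_j/z)}{\Gamma(1+n_j+\delta_j/z)}.
\]
Up to a common monomial in $z$, the generating series of the integrals is therefore
\[
\Big(a_0,\;L_E\,x^{-s_0h}\textstyle\bigoplus_\alpha c_\alpha\, b|_{F_\alpha}\Big).
\]

It remains to choose $b$. On $E^\zeta$, split $V$ into eigenclasses $V_\nu$ on which $\zeta$ acts by $\nu$. Split $TE$ likewise, writing the eigenvalue on its $j$th root as $e^{-2\pi\ii f_j}$ with $0\le f_j<1$. Let a prime indicate that $\lambda$ is replaced by $\lambda'$, and put
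\[
b=e^{-t\omega'/z}\Big(\sum_\nu\nu\Ch(V_\nu)'\Big)
\prod_j\sqrt{\tfrac z{2\pi}}\;z^{\delta_j'/z-f_j}\,\Gamma\Big(1-f_j+\frac{\delta_j'}z\Big).
\]
This characteristic class is regular at $\lambda'=0$. On $F_\alpha$ we have $n_j+\delta_j/z=\delta'_j/z-f_j$. Hence $c_\alpha b|_{F_\alpha}$ is the restriction of $e^{-t(\omega/z-s_0h)}\Psi_E(V)$.
\end{proof}

\subsection{Convergence}

From now on $F$ is convergent over $B$. Take $\sigma$ as the independent variable, in a large ball, and let $\lambda$ vary near a fixed positive number. We shall twice solve a linear equation by a Neumann series. In each case smallness is needed only modulo $Q$, because the higher $Q$-coefficients satisfy inhomogeneous equations with the same operator. Related convergence theorems are proved in \cite{IrConv,IrLoc,Koto}.

Put $\ell=L_F(\sigma)e^{\sigma/z}$. It satisfies
\[
z^2\partial_z\ell=(\sE\star)\ell-\ell\,(\sE\cup)-z[\mu,\ell].
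\]
At $x=0$ the first two terms form a nilpotent operator, which is as small as we please in a suitable norm. Gronwall's inequality and the Schwarz lemma in $x$ give, for each $\varepsilon>0$ and for $|x|$ small depending on $\varepsilon$,
\begin{equation}\label{eq:ell}
\ell^{\pm1}-1=O\big(|x|\,e^{\varepsilon/|z|}\big).
\end{equation}

\begin{lemma}\label{lem:R2}
For small $|x|$, the series $L^{\tw}(\rho)^{\pm1}$ converge and are $O(e^{C/|z|})$. The function $R_2$ is asymptotic to its formal expansion on a wide sector in direction $0$, and $R_2(-z)^*R_2(z)-1$ is exponentially small near the imaginary axis.
\end{lemma}

\begin{proof}
Put $\Gamma_-(z)=\Gamma_+(-z)^{-1}$. By the reflection formula, $\log\Gamma_+-\log\Gamma_-$ is exponentially small near the imaginary axis. Together with \eqref{eq:ell}, this will give the last assertion, since
\[
R_2(-z)^*R_2(z)=\ell\,\Gamma_-^{-1}\Gamma_+\ell^{-1}.
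\]

Glue $\log\Gamma_\pm$ by a partition of unity in $\arg z$, cut off outside the unit disc, and exponentiate. We obtain a smooth function $\widetilde\Gamma$ such that $\beta=\bar\partial\log\widetilde\Gamma$ has bounded support and is $O(e^{-c/|z|})$.

Let $A=\widetilde\Gamma\ell\widetilde\Gamma^{-1}$. By \eqref{eq:ell},
\[
\bar\partial A\cdot A^{-1}=\beta-A\beta A^{-1}=O\big(|x|e^{-c/(2|z|)}\big).
\]
A Neumann series for the Cauchy transform therefore solves $\bar\partial W=-W\,\bar\partial A\,A^{-1}$ with $W(\infty)=1$. The solution is holomorphic in the parameters and is uniformly $1+O(x)$. Expanding the Cauchy kernel shows that it has an asymptotic expansion in powers of $z$.

The product $WA$ is holomorphic on $\PP^1\setminus\{0\}$ and equals $1$ at $\infty$. Its coefficients in $x$ are moderate, so they are polynomials in $z^{-1}$. On the wide sector, $WA\,\Gamma_+\ell^{-1}$ differs from $W\widetilde\Gamma$ by an exponentially small term. Its expansion is thus an invertible power series. By uniqueness of formal Birkhoff factorization,
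\[
L^{\tw}(\rho)=\Eu(N)^{1/2}\,WA\,e^{-(\sigma+a)/z}\Eu(N)^{-1/2},\qquad
R_2=\Eu(N)^{1/2}\,WA\,\Gamma_+\ell^{-1}.
\]
The lemma follows.
\end{proof}

Let $\Omega$ be the $s$-plane with closed discs of radius $1/(8w)$ about the points of $\Lambda$ removed.

\begin{lemma}\label{lem:R1}
For small $|x|$, the series $R_1$ converges to a bounded function on $\Omega$. This function is asymptotic to its formal expansion as $z\to0$ near the imaginary axis.
\end{lemma}

\begin{proof}
Let $s_0\in\Lambda$ be positive. The matrix $\Phi=\Psi_E\circ\Stab\colon K(F)\to H^*(F)$ is block triangular. By \eqref{eq:restriction} its diagonal part is $\Phi_0=G\Psi_F$, which is regular and invertible at $s_0$. Define $\mathcal N_{s_0}$ by
\[
1+\mathcal N_{s_0}=L^{\tw}\,x^{-s_0h}\,\Phi\Phi_0^{-1}\,x^{s_0h}\,(L^{\tw})^{-1}.
\]
For negative $s_0$ use the opposite envelopes. Lemma~\ref{lem:poles}, with $t=0$, shows that $R_1(1+\mathcal N_{s_0})$ is regular at $s_0$.

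By triangularity, $\mathcal N_{s_0}$ is divisible by $x^{w|s_0|}$. Stirling's formula and Lemma~\ref{lem:R2} show that it is $O\big((C|x|)^{w|s_0|}\big)$ on the annulus $1/(8w)<|s-s_0|<1/(4w)$, uniformly in $s_0$.

For a function $f$ on this annulus, let $[f]_{s_0}$ be the negative part of its Laurent series, minus the value of that part at $s=0$. The supremum of $[f]_{s_0}$ on $\Omega$ is at most a fixed multiple of the supremum of $f$ on the annulus. Partial fractions give
\[
R_1=1-\sum_{s_0\in\Lambda}\big[R_1\mathcal N_{s_0}\big]_{s_0}.
\]
This equation determines $R_1$ recursively in powers of $x$. For small $|x|$ it is a contraction on bounded holomorphic functions on $\Omega$, which proves convergence. The terms of the sum decay exponentially in $|s_0|$, so it can be expanded termwise in $1/s$ near the imaginary axis.
\end{proof}

\begin{proposition}\label{pro:convergence}
The series $\sigma$ and the coefficients of $R$ converge, and $\tau\mapsto\sigma$ is a local isomorphism. The equivariant quantum product converges on $U\times\{|\lambda|<1\}$. The function $Y_E$ is holomorphic and invertible there for all $z$ in the universal cover of $\CC^\times$.
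\end{proposition}

\begin{proof}
By the two lemmas $L_E=R_1L^{\tw}$ converges. Since $L_E1=1-\tau/z+\cdots$, so does $\tau|_F=\sigma+a+O(x)$. The inverse function theorem gives the first assertion. It also gives convergence of $v\star{}=-z\,\partial_vL_E\,L_E^{-1}$ at $\lambda=1$, for $\tau$ in any bounded set and $|x|$ small. Homogeneity extends this to $|\lambda|=1$. The Taylor coefficients of $\star$ are polynomials in $\lambda$, so the maximum principle extends it to $|\lambda|\le1$.

The equation $zx\partial_xL_E=L_E\,\omega-\omega\star L_E$ has a regular singularity at $x=0$. Hence $L_E$ converges on the same domain, away from the locally finite family of hypersurfaces $s(h_\alpha-h_\beta)\in\ZZ\setminus\{0\}$. Its coefficients have poles only for $s\in\Lambda$. By \eqref{eq:divisor}, the series in Lemma~\ref{lem:poles} becomes $Y_E(\tau+t\omega)V$ when $x=e^t$. The maximum principle now extends $Y_E$ across all these hypersurfaces. Invertibility follows from \eqref{eq:pairing}.
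\end{proof}

\subsection{Summation}

We finish the proof of Theorem~\ref{thm:equivariant}. Write $\sigma^0_\alpha$ for the component of $\sigma$ in $H^0(F_\alpha)$, modulo $Q$. Choose $\tau'$ so that the component of $\tau'|_F-a$ in $H^0(F_\alpha)$ has imaginary part $2\pi\lambda_1\theta_\alpha$. At $\tau=\tau'+t\omega$ we then have $\Im\sigma^0_\alpha\to2\pi\lambda_1\theta_\alpha$ as $t\to-\infty$.

Let $\Delta(q)$ be the matrix with blocks $\Delta_{\beta\alpha}v=\Stab(v)|_{F_\beta}/e_\beta$. Its diagonal blocks are identities. By \eqref{eq:restriction}, the function $\cR=Y_E\Stab Y_F^{-1}$ satisfies
\[
\cR=R_1R_2\cdot Y_F\,\Delta\,Y_F^{-1}.
\]
Condition \eqref{eq:window} says that, for $\beta\ne\alpha$, the product $|q|^{\theta_\alpha-\theta_\beta}\Delta_{\beta\alpha}$ decays like a power of $|q|^{\pm1}$ both as $q\to0$ and as $q\to\infty$. For imaginary $z$ we have
\[
\big|e^{(\sigma^0_\alpha-\sigma^0_\beta)/z}\big|=|q|^{\Im(\sigma^0_\alpha-\sigma^0_\beta)/(2\pi\lambda_1)}.
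\]
So for $t\ll0$ the matrix $e^{-\sigma/z}\Psi_F(\Delta-1)\Psi_F^{-1}e^{\sigma/z}$ is exponentially small on the imaginary axis, at a rate independent of $t$. By \eqref{eq:ell}, $Y_F\Delta Y_F^{-1}-1$ is exponentially small there too. This persists on narrow sectors about the axis, and for nearby parameters.

On these narrow sectors, therefore, $\cR$ is asymptotic to $R$, and $\cR(-z)^*\cR(z)-1$ is exponentially small.

Lemmas~\ref{lem:R2} and~\ref{lem:R1} show that $Y_E=O(e^{C/|z|})$ for $s\in\Omega$, in any bounded range of $\arg z$. The maximum principle gives the same bound in the deleted discs, and \eqref{eq:pairing} gives it for $Y_E^{-1}$. The region between the two narrow sectors has opening less than $\pi$. By the Phragm\'en--Lindel\"of principle, $\cR^{\pm1}$ is bounded on a wide sector.

Finally, apply the Ramis--Sibuya theorem, recalled below, to $\cR(z)$ and $(\cR(-z)^*)^{-1}$. It shows that the expansion is Gevrey-$1$ on the whole sector. \qed

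\section{Wall-Crossing}\label{sec:walls}

We use two classical facts about a pair of opposite wide sectors; see \cite{LR,Sib}.
\begin{itemize}
\item[(RS)] (Ramis--Sibuya.) Two moderate holomorphic functions on these sectors, whose difference is exponentially small on the overlaps, have a common Gevrey-$1$ expansion in $\CC(\!(z)\!)$.
\item[(MS)] (Malgrange--Sibuya.) Let $J$ be a holomorphic matrix on the overlaps with $J-1$ exponentially small. Then $J=W_-^{-1}W_+$, where $W_\pm$ and their inverses are bounded and holomorphic on smaller wide sectors.
\end{itemize}
Both hold locally with holomorphic parameters, since the solutions are given by Cauchy integrals and Neumann series, as in Lemma~\ref{lem:R2}.

\subsection{Frames}

From now on $F$ satisfies Conjecture~\ref{conj}. Fix $\lambda_1\in(0,1)$ and a point $p_0=(\tau,\lambda_1)$ as in Theorem~\ref{thm:equivariant}. After a perturbation, $\sigma$ is generic and its eigenvalues satisfy $\Im(u_i-u_j)\notin2\pi\lambda_1\ZZ$ for $i\ne j$. Let $K(F)=\bigoplus K_i$ be the decomposition in direction $0$.

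Letting $z\to0$ along $\ii\RR_+$ in \eqref{eq:pairing}, we see that $\chi(K_i,K_j)=0$ if $\Im u_i<\Im u_j$. Hence the block-diagonal part $\chi_0$ of $\chi$ is unimodular.

Let $\pm$ denote the parity operator. Choose $\Theta$, preserving parity and each $K_i\otimes\CC$, with $e^{2\pi\ii\Theta}=\pm\chi_0^{-\top}\chi_0$. Let $u$ act on $K_i$ as $u_i$, and put
\[
Z=z^\Theta e^{-u/z},\qquad \eta(z)=Z(e^{-\pi\ii}z)^{-\top}\chi_0\,Z(z)^{-1}.
\]
Then $\eta(e^{\pi\ii}z)^\top=\pm\eta(z)$. So $\eta$ is a Laurent polynomial, and it does not depend on $u$.

Now let the $u_i$ be any germs of holomorphic functions at a point $p=(\tau,\lambda)$ with $\lambda>0$. The \emph{charge} of a term $q^k\sC_{ij}$, where $\sC_{ij}\colon K_j\to K_i$, is
\[
u_j-u_i+2\pi\ii k\lambda .
\]
Charges add under multiplication. Conjugation by $Z$ multiplies a term of charge $c$ by $e^{c/z}$, up to moderate factors. Leaving aside the case $i=j$, $k=0$, we call $p$ \emph{regular} if no charge vanishes, and we call $\phi$ \emph{admissible} if no charge lies in $e^{\ii\phi}\RR$. We only use $|\phi|<\pi/4$. At a regular point all but finitely many of these directions are admissible.

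Let $g$ be the matrix of the Poincar\'e pairing. A \emph{frame} at $p$, in an admissible direction $\phi$, consists of such germs $u_i$ and a $\ZZ[q^{\pm1}]$-linear isomorphism $\kappa\colon K(F)[q^{\pm1}]\to K_T(E)$ with the following property. On a wide sector in direction $\phi$, the function
\[
P=Y_E\,\kappa\,Z^{-1}
\]
is asymptotic to an invertible formal Laurent series $\sP$ satisfying $\sP(-z)^\top g\,\sP(z)=\eta(z)$. We write $\sY=\sP Z$ for the corresponding formal solution.

Frames for the non-equivariant theories of $E$ and $F$ are defined in the same way, with $q=1$, $k=0$ and any $\phi\in\RR$. The lemmas below apply to them too.

Let $\chi_\kappa(q)$ be the matrix of $\chi(\kappa\,\cdot,\kappa\,\cdot)$. On the opposite sector put $P_-(z)=g^{-1}P(-z)^{-\top}\eta(z)$. By \eqref{eq:pairing}, near $\arg z=\phi+\frac\pi2$ we have
\begin{equation}\label{eq:jump}
P_-^{-1}P=Z\,\sC\,Z^{-1},\qquad \sC=\chi_0^{-1}\chi_\kappa(q).
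\end{equation}
On the other overlap the jump is the $\eta$-adjoint of this one, taken at $-z$. It has the same form, with $\chi_0^{-\top}\chi_\kappa(q^{-1})^\top$ in place of $\sC$. Both matrices have entries in $\ZZ[q^{\pm1}]$. For a frame, $P_-$ is also asymptotic to $\sP$, and therefore
\begin{equation}\label{eq:halfplane}
\Im(e^{-\ii\phi}c)<0\quad\text{for the charge $c$ of every non-zero term of $\sC-1$.}
\end{equation}

\begin{lemma}
The map $\Stab$ defines a frame at $p_0$ in direction $0$.
\end{lemma}

\begin{proof}
The matrix $P_F=Y_FZ^{-1}$ is moderate by hypothesis. By \eqref{eq:QDE}, its determinant modulo $Q$ has the form $c\,z^{b}e^{b'/z}$ with $c\neq0$. Moderate growth on a wide sector forces $b'=0$, so $P_F^{-1}$ is moderate too. The jumps \eqref{eq:jump} for $F$ are exponentially close to $1$, by semiorthogonality. Thus (RS) shows that $P_F$ gives a frame for $F$. Theorem~\ref{thm:equivariant} now gives the frame $P=\cR P_F$ for $E$.
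\end{proof}

\subsection{Mutations}

The next two lemmas are a periodic version of the mutation of Stokes bases under isomonodromic deformation \cite{Dub,GGI,SS}.

\begin{lemma}\label{lem:persist}
Let $D$ be a connected open set of parameters on which the $u_i$ are holomorphic and \eqref{eq:halfplane} holds. If $(u,\kappa)$ is a frame at one point of $D$, then $\sP$ continues holomorphically to $D$, and it is the Gevrey-$1$ expansion of $P$ at every point of $D$.
\end{lemma}

\begin{proof}
The jumps $P_-^{-1}P$ are exponentially close to $1$. On a small ball in $D$, write them as $W_-^{-1}W_+$ using (MS). Then $PW_+^{-1}=P_-W_-^{-1}$ is single-valued on a punctured disc in $z$, and its Laurent coefficients are holomorphic in the parameters.

If $P$ is moderate on an open subset of the ball, then the sufficiently negative coefficients vanish there, and hence on the whole ball. By (RS), $W_+$ has a Gevrey expansion, and so $P$ has one. Now use connectedness. The identity $\sP(-z)^\top g\sP(z)=\eta$ persists, and it implies invertibility.
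\end{proof}

\begin{lemma}\label{lem:mutate}
If there is a frame at a regular point in one admissible direction, then there is a frame in every admissible direction, with the same $u$ and $\sP$. If the first is $K(B)$-linear, and each $K_i$ is a $K(B)$-submodule, then the others are $K(B)$-linear.
\end{lemma}

\begin{proof}
Suppose that $\phi<\phi_0<\phi'$ are close together, and that $\phi_0$ is the only inadmissible direction in $[\phi,\phi']$. The charges in $\sC-1$ have arguments in $[\phi_0-\pi,\phi)$. Let $\sC_0$ be $1$ plus the terms whose argument is $\phi_0-\pi$. Only finitely many charges lie on that ray, so $\sC_0-1$ is nilpotent. Thus $\kappa'=\kappa\,\sC_0^{-1}$ is an isomorphism over $\ZZ[q^{\pm1}]$. The corresponding function is
\[
P'=P\cdot Z\sC_0^{-1}Z^{-1}=P_-\cdot Z\,\sC\sC_0^{-1}Z^{-1}.
\]

The first expression is asymptotic to $\sP$ for $\arg z$ near $[\phi'-\frac\pi2,\phi+\frac\pi2]$. The charges in $\sC\sC_0^{-1}-1=(\sC-\sC_0)\sC_0^{-1}$ have arguments in $(\phi_0-\pi,\phi)$, hence in $(\phi'-\pi,\phi)$. So the second expression is asymptotic to $\sP$ for $\arg z$ near $[\phi+\frac\pi2,\phi'+\frac\pi2]$. This gives a frame in direction $\phi'$.

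If no inadmissible direction is crossed, the same argument applies with $\sC_0=1$. To decrease $\phi$, use the other overlap. Under the last hypothesis, multiplication by an element of $K(B)$ has the same adjoint for $\chi_0$ and for $\chi_\kappa$. It therefore commutes with $\sC$ and with $\sC_0$.
\end{proof}

Admissibility is an open condition. By compactness, the two lemmas carry a frame along any path of regular points on which the $u_i$ continue analytically. The formal solution $\sY$ undergoes analytic continuation, and $\kappa$ changes finitely many times.

\subsection{The Exponents}

For a constant vector field $\xi$ on the space of $(\tau,\lambda)$, put $\sA_\xi=z(\xi\sY)\sY^{-1}$. By \eqref{eq:QDE}, $\sA_{\partial_v}=-v\star$. Let $\Pi_i=\sP\,1_{K_i}\sP^{-1}$, where $1_{K_i}$ is the projection onto $K_i$.

\begin{lemma}\label{lem:exponents}
Suppose that $\sA_\xi$ is a power series in $z$. Then $\sY(p+tz\xi)\sY(p)^{-1}$ is a power series in $z$ with constant term $\exp(t\sA_\xi|_{z=0})$. The eigenvalues of $\sA_\xi|_{z=0}$ are the numbers $-\xi u_i$. If these are distinct, then the $\Pi_i$ are power series, and their constant terms are the spectral projectors of $\sA_\xi|_{z=0}$.
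\end{lemma}

\begin{proof}
The product solves $\partial_tX=\sA_\xi(p+tz\xi)X$ with $X|_{t=0}=1$, which gives the first assertion. It also equals $\sum_ie^{-t\,\xi u_i}\Pi_i(t)$, where $\Pi_i(0)=\Pi_i$ and each $z$-coefficient of $\Pi_i(t)$ is polynomial in $t$. The rest follows from the linear independence of exponential polynomials with different exponents.
\end{proof}

In particular, the forms $d_\tau u_i$ are the eigenvalues of quantum multiplication. The operator $\vartheta+\partial_{\sE}+\mu$ annihilates $\sY$, and the leading coefficient of this equation gives
\begin{equation}\label{eq:homogeneous}
(\partial_{\sE}+\lambda\partial_\lambda)u_i=u_i.
\end{equation}
The same relation for $F$ shows that the $d_\tau u_i$ are distinct at $p_0$.

These forms continue along any path which avoids a proper analytic subset of $U\times\{|\lambda|<1\}$. We take $\lambda_1$ so that the slice $U\times\{\lambda_1\}$ is not contained in that subset. The $u_i$ then continue by integration along generic paths in the slice. Such paths consist of regular points, because the functions $u_i-u_j$ are non-constant. Hence \emph{the frame at $p_0$ can be carried to a dense set of points of $U\times\{\lambda_1\}$}.

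\section{The Non-Equivariant Limit}\label{sec:limit}

\subsection{The Shift Operator}

Write $\sA=\sA_{\partial_\lambda}$. Near $p_0$ we have $\sY=R\,\sY_F(\sigma)$, where $\sY_F$ is the formal solution for $F$. Since $\tau\mapsto\sigma$ is a local isomorphism, some vector field $\partial_\lambda+\partial_v$ annihilates $\sigma$. It follows that
\begin{equation}\label{eq:A}
\sA=\sA_0+\sA_1z+\cdots,\qquad \sA_0=(\sA_01)\star{}.
\end{equation}
These properties persist under analytic continuation.

A frame remains a frame if we multiply $\kappa|_{K_i}$ by $q^{k_i}$ and replace $u_i$ by $u_i-2\pi\ii k_i\lambda$, for integers $k_i$. We call this \emph{renormalization}. It adds $2\pi\ii\sum k_i\Pi_i$ to $\sA$. Lemma~\ref{lem:exponents}, applied to a generic $\partial_v$, shows that \eqref{eq:A} is preserved.

Consider the shift operator
\[
\bS=Y_E(\tau,\lambda+z,z)\,Y_E(\tau,\lambda,z)^{-1}.
\]
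Since $q$ is invariant under $\lambda\mapsto\lambda+z$, this does not depend on the choice of a basis of $K_T(E)$. It is single-valued in $z$, because the monodromy of $\Psi_E$ is, up to sign, tensor product with $\det TE$.

\begin{lemma}\label{lem:shift}
The operator $\bS$ is holomorphic and invertible at $z=0$, for all $\tau\in U$ and $|\lambda|<1$.
\end{lemma}

\begin{proof}
Near $p_0$ we may compute $\bS$ from $PZ$ on one sector, and from $P_-Z=Y_E\kappa\sC^{-1}$ on the other. So $\bS$ is meromorphic at $z=0$, with Laurent series $\sY(\lambda+z)\sY(\lambda)^{-1}$. By Lemma~\ref{lem:exponents} this is an invertible power series. By Proposition~\ref{pro:convergence}, the Laurent coefficients of $\bS^{\pm1}$ are holomorphic on $U\times\{|\lambda|<1\}$. The negative ones therefore vanish identically.
\end{proof}

\subsection{The Limit of the Formal Solution}\label{sec:flow}

Write $\bS=\sum\bS_kz^k$ and fix $\tau_*\in U$. Choose small disjoint discs about the eigenvalues of $\bS_0(\tau_*,0)$, and a branch $\Log$ of the logarithm on their union. On a polydisc $D$ about $(\tau_*,0)$ we then have the holomorphic matrix $\Log\bS_0$ and the vector field
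\[
\xi=\partial_\lambda+\partial_v,\qquad v=(\Log\bS_0)1 .
\]
These data do not depend on any frame.

Now choose $\lambda_1$ small, and carry the frame from $p_0$ to a point $p_1=(\tau_1,\lambda_1)$ near $(\tau_*,0)$. We can arrange the following:
\begin{enumerate}
\item the flow line of $\xi$ modulo $Q$ through $p_1$ stays in $D$ for $|\lambda|<2\lambda_1$;
\item at $p_1$ the numbers $\Re u_i$ are distinct, and the numbers $\Im u_i$ are distinct modulo $2\pi\lambda_1\ZZ$.
\end{enumerate}
Let $p_*$ be the point of this flow line where $\lambda=0$.

\begin{proposition}\label{pro:formal}
After renormalization, $u$ and $\sP$ extend holomorphically to a neighborhood of the flow line, and the $u_i$ are constant along it.
\end{proposition}

\begin{proof}
Near $p_1$ we have $\bS_0=e^{\sA_0}$, and $\sA_0$ has eigenvalues $-\partial_\lambda u_i$. Renormalize so that these are values of $\Log$. Then $\sA_0=\Log\bS_0$ extends to $D$, and it equals $v\star$ by \eqref{eq:A}.

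Solve the differential equation in Lemma~\ref{lem:exponents} order by order in $z$, and put $t=1$. For $k\geq1$ this gives
\[
\bS_k=\int_0^1e^{(1-t)\sA_0}\sA_k\,e^{t\sA_0}\,dt+\cdots,
\]
where the dots depend holomorphically on $\sA_0,\dots,\sA_{k-1}$ and their derivatives in $\lambda$. No two eigenvalues of $\Log\bS_0$ differ by a non-zero multiple of $2\pi\ii$. So the integral is an invertible linear function of $\sA_k$ throughout $D$. By induction every $\sA_k$ extends to $D$.

Thus $\xi\sY=\mathsf B\sY$, where $\mathsf B=(\sA-\sA_0)/z$ is a power series with coefficients holomorphic on $D$. Let $\varphi$ be the projection to $\{\lambda=\lambda_1\}$ along the flow of $\xi$. Let $\mathsf T$ be the invertible power series in $z$ with $\xi\mathsf T=\mathsf B\mathsf T$ and $\mathsf T|_{\lambda=\lambda_1}=1$. Near $p_1$ we have
\begin{equation}\label{eq:transport}
\sY=\mathsf T\cdot\varphi^*\sY .
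\end{equation}
The right-hand side is defined near the whole flow line. It has the form $\sP Z$, since the terms of $\varphi$ which involve $Q$ contribute only polynomials in $z^{-1}$ at each order in $Q$.
\end{proof}

The equations \eqref{eq:QDE} for $\sY$, and the identity $\sP(-z)^\top g\sP(z)=\eta$, continue to hold.

\subsection{The Limit of the Frame}

By (2), the points of the flow line with $0<\lambda\le\lambda_1$ are regular, so they all carry frames. To control these as $\lambda\to0$ we sum $\sP$ by a second method.

\begin{lemma}\label{lem:uniform}
Modulo $Q$, the series $\sP$ has a Borel sum $P^\circ$ uniformly on a neighborhood of $p_*$. Define $\sC^\circ$ by $(P^\circ_-)^{-1}P^\circ=Z\sC^\circ Z^{-1}$ near $\arg z=\frac\pi2$. Then $(\sC^\circ-1)_{ij}=0$ unless $\Im u_j<\Im u_i$ at $p_*$.
\end{lemma}

\begin{proof}
By the Borel--Ritt theorem, choose a function $P^1$ asymptotic to $\sP$ for $|\arg z|<3\pi/4$, holomorphic in the parameters. Then $P^1WZ$ solves the equation $z\vartheta Y=(\sE\star{}-z\mu)Y$ if and only if
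\[
\vartheta(Z^{-1}WZ)=Z^{-1}bWZ,
\]
where $b$ is a matrix which is $O(|z|^n)$ for all $n$.

Use the coordinates $s$ and $y=1/z$, in which $\vartheta=-y\partial_y$. For small $\varepsilon$ and large $r$, we work on the domain
\[
y\in r(1+|s|)+\big\{|\arg|<\tfrac\pi2+\varepsilon\big\}.
\]
On it $z$ and $\lambda=s/y$ are uniformly small. It contains the product of a disc about $\lambda=0$ with a wide sector. We solve
\[
W_{ij}(y)=\delta_{ij}+\int_y^\infty Z_i(y)Z_i(y')^{-1}\,(bW)_{ij}(y')\,Z_j(y')Z_j(y)^{-1}\,\frac{dy'}{y'},
\]
with $s$ held fixed. The path is a ray in one of the two directions $e^{\pm\ii(\pi/2-2\varepsilon)}$. It stays in the domain, and $|y'|\ge c(|y|+|y'-y|)$ along it.

Write $u_{ij}=u_i-u_j$. The exponent in the kernel is $y'u_{ij}(s/y')-y\,u_{ij}(s/y)$, and its derivative in $y'$ is close to $u_{ij}(p_*)$. For $i\ne j$ we have $\Im u_{ij}(p_*)\neq0$, so the real part of the exponent decreases in one of the two directions. We choose that direction. The rest of the kernel has polynomial growth. For large $r$ the integral equation is therefore a contraction, and $W-1=O(|z|^n)$ for all $n$. Put $P^\circ=P^1W$.

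The matrix $\sC^\circ$ is a pairing of solutions, so $\vartheta\sC^\circ=0$. Also $Z(\sC^\circ-1)Z^{-1}=O(|z|^n)$ for all $n$. Letting $(\lambda,z)\to0$ with $s$ fixed gives the asserted vanishing of blocks. In each remaining block, the value of $Z(\sC^\circ-1)Z^{-1}$ at $(\lambda,z)$ is obtained from its bounded value at $(2\lambda,2z)$ by an exponentially small factor. So the jumps are uniformly exponentially close to $1$, and (RS) shows that $P^\circ$ is the Borel sum.
\end{proof}

Choose a point $p_2$ of the flow line which lies in this neighborhood, has $\lambda>0$, and has $0$ as an admissible direction. Let $\kappa$ be the frame at $p_2$ in direction $0$. By Lemma~\ref{lem:persist} and Watson's lemma, $P=P^\circ$ modulo $Q$ near $p_2$. Hence $\sC=\sC^\circ$, and
\begin{equation}\label{eq:triangular}
(\sC-1)_{ij}=0\quad\text{unless}\quad\Im u_j<\Im u_i .
\end{equation}

Thus the finitely many inequalities \eqref{eq:halfplane} hold at $p_*$ as well as at $p_2$. They are linear in $\lambda$ along the flow line, so they hold on the segment between these points. Lemma~\ref{lem:persist} now shows, to all orders in $Q$, that
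\begin{equation}\label{eq:limit}
Y_E\,\kappa\,Z^{-1}\ \text{is the Borel sum of $\sP$ near $p_*$.}
\end{equation}

Put $\lambda=0$ and $q=1$. We obtain a non-equivariant frame $\kappa\colon K(F)\to K(E)$. By \eqref{eq:triangular} it is an isometry on each $K_i$, and the images of the $K_i$ are semiorthogonal. By Lemma~\ref{lem:exponents} and \eqref{eq:homogeneous}, the $u_i$ are the distinct eigenvalues of $\sE\star$ on an open subset of $U$. The generic points form a connected set. So Lemmas~\ref{lem:persist} and~\ref{lem:mutate} carry this frame to every generic point and every admissible direction. This proves Theorem~\ref{thm:general}.

\subsection{Higher Genus}

Suppose now that $F\to B$ is finite. By \S\ref{sec:Gamma} all of the above applies, with $K_\alpha=K(F_\alpha)$ and $u_\alpha=\sigma^0_\alpha$, and all our frames are $K(B)$-linear. It remains to carry $R$, $\sigma$ and the identity \eqref{eq:ancestor} from $p_0$ to $p_*$.

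By \eqref{eq:pairing} the monodromy of $\Psi_F$ is $e^{2\pi\ii\Theta}$, so $\Xi=z^{\Theta}\Psi_F^{-1}$ is a Laurent polynomial in $z$. Near $p_0$ we have
\begin{equation}\label{eq:Birkhoff}
\sP\,\Xi=R\cdot\big(L_F(\sigma)e^{u/z}\big).
\end{equation}
At each order in $Q$, the second factor and its inverse are polynomials in $z^{-1}$, and they equal $1$ at $z=\infty$. So \eqref{eq:Birkhoff} is a Birkhoff factorization.

Modulo $Q$, the inverse of the second factor is the unique solution of a finite linear system with holomorphic coefficients. The factorization therefore continues along with $\sP$, away from a proper analytic subset. The higher $Q$-coefficients are then found by splitting Laurent series additively, which creates no new singularities. We read off $\sigma$ from the coefficient of $z^{-1}$. Equation \eqref{eq:Birkhoff} persists, because $L_F$ is entire in $\sigma$. We choose the path from $p_0$ to $p_1$ to avoid this analytic subset.

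Renormalization changes $\sigma$ only in $H^0(F)$, which does not affect $\cA_F(\sigma)$. By \eqref{eq:transport}, the formulas $R=\mathsf T\,\varphi^*R$ and $\sigma=\varphi^*\sigma$ continue both series from $p_1$ to $p_*$.

Next consider the correlators on the right of \eqref{eq:ancestor}. They are finite sums over stable graphs \cite{Giv}, with additional insertions of $z\big(1-R(-z)^{-1}1\big)$ at the vertices. Let $r_\alpha$ be the component of $R(0)^{-1}1$ in $H^0(F_\alpha)$, modulo $Q$. It is non-zero, because \eqref{eq:QDE} gives
\[
R(0)^{-1}v=(\partial_v\sigma)\star R(0)^{-1}1\qquad\text{for all even $v$.}
\]
The dilaton equation sums the insertions of $(1-r_\alpha)z$ to a power of $r_\alpha^{-1}$. Every other additional insertion is divisible by $Q$ or has complex degree at least two. For dimensional reasons only finitely many of these contribute at each order in $Q$.

Each correlator is thus, at each order in $Q$, a polynomial in the $r_\alpha^{-1}$ and the coefficients of $R^{\pm1}$, with coefficients entire in $\sigma$. So it is holomorphic wherever $R^{\pm1}$ and $\sigma$ are.

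Taking $\lambda=1$, we see that the equivariant ancestor correlators of $E$ converge on a domain independent of the genus and of the insertions. As in Proposition~\ref{pro:convergence}, they then converge on $U\times\{|\lambda|<1\}$, where $U$ may be taken to be the domain obtained there. Both sides of \eqref{eq:ancestor} are now holomorphic along our path, so the identity holds near $p_*$.

At $\lambda=0$ this is the relation $\cD_E=\widehat M\cD_F$. By \eqref{eq:limit} and \eqref{eq:Birkhoff}, the Borel sum of $R$ is $Y_E\,\kappa\,Y_F(\sigma)^{-1}$. This is \eqref{eq:induced}.

\subsection{Grading}

Formula \eqref{eq:Psi} gives
\[
\big(z\partial_z+\mu-c_1(X)/z\big)\circ\Psi_X=\Psi_X\circ z\partial_z .
\]
Since $\kappa$ is constant, $\Psi_E\kappa\Psi_F^{-1}$ intertwines these operators for $F$ and for $E$. By \eqref{eq:induced} this is a differential equation for $\cR$, and it passes to the asymptotic series $R$. After replacing $z$ by $-z$, it says that $M$ intertwines the grading operators $l_0=z\partial_z+\frac12+\mu+c_1/z$ of $F$ and of $E$. The proof of Theorem~\ref{thm:main} is complete.

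\end{document}
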